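\documentclass{amsart}
\usepackage{amssymb}

\title[Character varieties of free groups]{Betti numbers and rational homotopy type of the character varieties of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cI}{\mathcal I}
\newcommand{\Sn}{\mathfrak S_n}
\newcommand{\git}{/\!/}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\codim}{codim}


\begin{document}

\maketitle

{\bf Abstract.}
We prove that the $SL_n(\C)$-character variety of a free group of rank $g$ has the rational homotopy type of a wedge of spheres, and we give for all $g$ and $n$ a formula for the number of spheres of each dimension. The formula also describes the mixed Hodge structure and the action of the automorphisms of the free group. It rests on a deformation of the series counting indecomposable permutations by inversions. The same deformation gives the Betti numbers of the variety of right ideals of codimension $n$ in the group algebra.

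\medskip
Mathematics Subject Classification Numbers: Primary: 14M35, Secondary: 05A15, 55N91, 55P62

\section{Introduction}

The free group $F_2$ has as many subgroups of index $n$ as there are indecomposable permutations of $n+1$ letters \cite{DF}. Bacher and Reutenauer \cite{BR} found a linear counterpart. Up to explicit powers of $q$ and $q-1$, the right ideals of codimension $n$ in $\mathbb F_q[F_2]$ are counted by the polynomial $P_{n+1}(q)$ which enumerates these permutations by inversions. They read their formula as a decomposition into cells, and they ask what happens for a free group $F_g$ of higher rank.

A right ideal of codimension $n$ is a representation of dimension $n$ with a cyclic vector. Forgetting the vector and passing to the semisimplification leads to the \emph{character variety} of $F_g$. Mozgovoy and Reineke \cite{MR} counted its points over finite fields, by means of the polynomials $P_k$ and their analogues in higher rank. Florentino, Nozad and Zamora \cite{FNZ} showed that the corresponding $E$-polynomials for $SL_n$ and $PGL_n$ agree.

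Such counts are Euler characteristics, and they leave the cohomology itself undetermined. The difficulty is that the character variety is in general both singular and noncompact. Florentino and Lawton \cite{FL} proved that for $SL_n(\C)$ it is homotopy equivalent to the space of $g$-tuples in $SU(n)$ up to simultaneous conjugation. Baird \cite{Ba} computed the Betti numbers of this space for $n=2$. It is a sphere for $(g,n)=(3,2)$ and $(2,3)$, see \cite{BC,FL}, and Lawson \cite{La} determined the limit $n\to\infty$ for the unitary groups. To our knowledge, no formula for the Betti numbers was known for general $n$.

Our main result gives these Betti numbers for all $g$ and $n$, together with the Hodge numbers and the action of $\mathrm{Aut}(F_g)$ (Theorem \ref{main}). We deduce that the variety is rationally a wedge of spheres (Theorem \ref{wedge}). We also compute the cohomology of the variety of right ideals (Theorem \ref{ideals}). That variety is smooth, and known methods suffice for it.

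A first ingredient is the exact sequence of Atiyah and Bredon for torus actions. For a circle it is the localization argument behind Baird's formula, and it has been applied to other orbit spaces by Ayzenberg and Masuda \cite{AM}. It yields an alternating sum of Betti numbers. The heart of the proof is a vanishing theorem (Theorem \ref{vanish}), which shows that no cancellation occurs in this sum. We reduce it to products of projective spaces, and then to linear actions, whose orbit spaces were studied by Hughes and Swartz \cite{HS}.

\section{Main result}\label{sectmain}

We fix $g\geq 1$. Cohomology has rational coefficients. For a complex reductive group $G$, the character variety $\cX(G)=G^g\git G$ is the affine quotient of $\mathrm{Hom}(F_g,G)=G^g$ by conjugation. Endomorphisms of $F_g$ act on it by composition.

Let $f=\sum c_w w$ be a series with integer coefficients in the variables $u$, $y_1,\dots,y_g$, $z$, all of whose monomials $w$ are divisible by $z$. We set $\Exp(f)=\prod_w(1-w)^{-c_w}$, and we write $\Log$ for the inverse operation. Consider
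\begin{equation}\label{defZ}
\cZ=\sum_{n\geq0}h_nz^n,\qquad
h_n=\prod_{i=0}^{n-1}\frac{(1-u^iy_1)\cdots(1-u^iy_g)}{1-u^{i+1}} .
\end{equation}
We define series $\Pi_n(u;x_1,\dots,x_g)$ by
\begin{multline}\label{defPi}
\Exp\big((1-u)\Log\cZ\big)\\
=1+\prod_{c=1}^g(1-y_c)\sum_{n\geq1}\Big(1+(-1)^{n-1}\Pi_n(u;-y_1,\dots,-y_g)\Big)z^n .
\end{multline}

\begin{theorem}\label{main}
For $n\geq2$, the series $\Pi_n$ is a polynomial with nonnegative coefficients, and
$$\sum_d\dim H^d\big(\cX(SL_n(\C))\big)\,t^d=1+t^{n-1}\,\Pi_n(t^2;t,\dots,t).$$
More precisely, the following statements hold.

(i) The reduced cohomology of $\cX(SL_n(\C))$ is a direct sum of subspaces $H_{a,m}$ with $a,m\geq 0$. The space $H_{a,m}$ lies in degree $2a+m+n-1$ and has Hodge type $(a+m,a+m)$.

(ii) The endomorphisms of $F_g$ act on $H_{a,m}$ through their matrices in $M_g(\mathbb Z)$, by a polynomial representation which is homogeneous of degree $m$. If $\chi_{a,m}(x_1,\dots,x_g)$ denotes its character, then $\Pi_n=\sum_{a,m}u^a\chi_{a,m}$.

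(iii) The natural maps
$$\cX(SL_n(\C))\to\cX(PGL_n(\C))\quad\hbox{and}\quad \cX(SL_n(\C))\times(\C^*)^g\to\cX(GL_n(\C))$$
induce isomorphisms in cohomology.
\end{theorem}

\begin{theorem}\label{wedge}
The variety $\cX(SL_n(\C))$ is simply connected and has the rational homotopy type of a wedge of spheres.
\end{theorem}

For $n=2$ we get $\Pi_2=\sum_m e_m(x_1,\dots,x_g)(u^{m-2}+u^{m-4}+\cdots)$, where $e_m$ is the elementary symmetric polynomial and only positive exponents of $u$ are kept. This is Baird's formula. Here are some small cases:
$$\begin{array}{|c|l|}
\hline
(g,n)&\hbox{Poincar\'e polynomial}\\
\hline\hline
(3,2)&1+t^6\\
(2,3)&1+t^8\\
(2,4)&1+2t^{12}+t^{15}\\
(3,3)&1+6t^8+3t^{10}+3t^{11}+t^{12}+3t^{13}+t^{16}\\
\hline
\end{array}$$
The first two rows are the spheres mentioned above. At $t=-1$ all four rows give the Euler characteristic $\varphi(n)n^{g-2}$ found in \cite{MR}.

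Indecomposable permutations appear when $g=2$ and $u=y_1=y_2=q$. We then have $h_n=(1-q)\cdots(1-q^n)$, and the generating series of \cite{BR} reads
$$\cZ=\Big(1-\sum_{k\geq1}(1-q)^kP_k(q)z^k\Big)^{-1}.$$
This specialization remembers the weight of a cohomology class, but only the parity of its degree. Keeping $u$ and the $y_c$ apart restores the degree.

The same series governs the variety $\cI_n$ of right ideals of codimension $n$ in $\C[F_g]$. For a variety whose Hodge types are all of the form $(i,i)$, the \emph{mixed Hodge polynomial} is $\sum_{d,i}\dim \mathrm{Gr}^W_{2i}H^d\,q^it^d$.

\begin{theorem}\label{ideals}
Set $y_1=\dots=y_g=y$ and define $I_n(u,y)$ recursively by
\begin{equation}\label{recI}
h_n=\sum_{m=0}^n u^{(n-m)(1+(g-1)m)}\,I_m\,h_{n-m}.
\end{equation}
All Hodge types of $\cI_n$ are of the form $(i,i)$, and its mixed Hodge polynomial is $I_n(qt^2,-qt)$.
\end{theorem}

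For $g=2$ one finds $I_2=(1-y)^2(1+u-2uy)$. The Poincar\'e polynomial of $\cI_2$ is thus $(1+t)^2(1+t^2+2t^3)$. The specialization $q^6I_2(q^{-1},q^{-1})=(q-1)^3(q^3+2q^2)$ is the number of right ideals given in \cite{BR}.

\section{A theorem of Atiyah and Bredon}\label{sectAB}

Let $T$ be a compact torus. All $T$-spaces below are locally compact invariant semi-algebraic subsets of real representations of $T$. We write $H_c^*$ and $H^*_{T,c}$ for ordinary and equivariant cohomology with compact supports. Subtori are connected. We set $R=H^*(BT)$, and $R_S=H^*(B(T/S))\subset R$ for a subtorus $S$.

Given a $T$-space $Y$, let $Y_s$ be the closed set of points whose orbit has dimension at most $s$. We put
$$C^s(Y)=H^*_c\big((Y_s\setminus Y_{s-1})/T\big),\qquad A^s(Y)=H^*_{T,c}(Y_s\setminus Y_{s-1}).$$
The connecting homomorphisms turn these spaces into complexes $C(Y)$ and $A(Y)$ indexed by $s$. A class of degree $d$ in $C^s(Y)$ or $A^s(Y)$ has \emph{reduced degree} $d-s$. The differentials preserve the reduced degree. The complex $C(Y)$ is the first page of a spectral sequence converging to $H_c^*(Y/T)$. We denote its cohomology by $H^sC(Y)$.

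Let $Y^S$ be the fixed set of $S$, and let $Y^{(S)}\subset Y^S$ be the set of points whose stabilizer has identity component $S$. The torus $T/S$ acts on $Y^{(S)}$ with finite stabilizers. Hence
$$B_S(Y)=H^*_c(Y^{(S)}/T)=H^*_{T/S,c}(Y^{(S)})$$
is an $R_S$-module. In particular $B_T(Y)=H_c^*(Y^T)$. We have
\begin{equation}\label{strata}
C^s(Y)=\bigoplus_{\codim S=s}B_S(Y),\qquad A^s(Y)=\bigoplus_{\codim S=s}R\otimes_{R_S}B_S(Y),
\end{equation}
and pulling back from the orbit space embeds $C(Y)$ as a subcomplex of $A(Y)$. The differential of $C(Y)$ has components $B_{S'}(Y)\to B_S(Y)$, where $S$ has codimension one in $S'$. They can be computed in the $T/S$-space $Y^S$, and are therefore $R_{S'}$-linear. The differential of $A(Y)$ is their $R$-linear extension.

Recall that $\dim H_c^*(Y^T)\leq\dim H^*_c(Y)$, with equality if and only if $H^*_{T,c}(Y)$ is a free $R$-module. We call $Y$ \emph{formal} in this case. If $Y$ is formal, then so is the $T/S$-space $Y^S$, since $\dim H^*_c(Y^S)$ lies between these two numbers. The following result is due to Atiyah \cite{At} and Bredon \cite{Br2}, see also \cite{AFP}. For noncompact $Y$ it is applied to the one-point compactification.

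\begin{theorem}\label{AB}
If $Y$ is formal and $r=\dim T$, the sequence
$$0\to H^*_{T,c}(Y)\to A^0(Y)\to A^1(Y)\to\dots\to A^r(Y)\to0$$
is exact.
\end{theorem}

Let $Y$ be formal and let $S$ have codimension $s\geq1$. Applying Theorem \ref{AB} to the $T/S$-space $Y^S$, we get an exact sequence
\begin{equation}\label{coker}
A^{s-2}(Y^S)\to A^{s-1}(Y^S)\to B_S(Y)\to0,
\end{equation}
where
$$A^i(Y^S)=\bigoplus_{S'\supset S,\ \codim S'=i}R_S\otimes_{R_{S'}}B_{S'}(Y)\qquad(i\geq0).$$
For $s=1$, the first term of (\ref{coker}) is to be read as the submodule
$$M_S(Y)=H^*_{T/S,c}(Y^S)\subset R_S\otimes B_T(Y).$$

For formal spaces $Y$ and $Y'$, call a linear map $\phi:B_T(Y)\to B_T(Y')$ \emph{admissible} if $1\otimes\phi$ sends $M_S(Y)$ into $M_S(Y')$ for every $S$ of codimension one. We do not require that $\phi$ preserve degrees or come from a continuous map.

\begin{lemma}\label{functor}
An admissible map $\phi$ extends in a unique way to a morphism of complexes $C(Y)\to C(Y')$ consisting of $R_S$-linear maps $B_S(Y)\to B_S(Y')$. This morphism is onto if $\phi$ is onto.
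\end{lemma}

\begin{proof}
We argue by induction on the codimension $s$ of $S$. The maps already constructed give a morphism between the first two terms of (\ref{coker}) for $Y$ and for $Y'$. For $s=1$ this is admissibility, and for $s\geq2$ it is the induction hypothesis. The induced map on cokernels is the only $R_S$-linear map $B_S(Y)\to B_S(Y')$ which commutes with the differentials. It is onto if the map on the middle terms is onto.
\end{proof}

By uniqueness, the construction respects compositions and identities.

\begin{lemma}\label{ses}
Let $Y'$ be a closed invariant subspace of $Y$. If $Y$ and $Y'$ are formal and the restriction $H_c^*(Y^T)\to H_c^*(Y'^T)$ is onto, then
$$0\to C(Y\setminus Y')\to C(Y)\to C(Y')\to0$$
is an exact sequence of complexes.
\end{lemma}

\begin{proof}
The restrictions $B_S(Y)\to B_S(Y')$ extend an admissible surjection, so they are onto by Lemma \ref{functor}. The long exact sequence of each pair $(Y^{(S)}/T,Y'^{(S)}/T)$ thus breaks into short exact sequences.
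\end{proof}

\section{Linear actions attached to graphs}\label{sectgraphs}

Let $\Gamma$ be a finite graph with vertex set $J$. Loops and multiple edges are allowed, and each edge is given an arbitrary orientation. The torus $T=(S^1)^J$ acts on the space $V_\Gamma$ which has one complex coordinate for each edge: the coordinate of an edge from $i$ to $j$ is multiplied by $t_i/t_j$. The space $V_\Gamma$ is formal. Its orbits have dimension at most $|J|-1$.

The next lemma is a filtered form of a result of Hughes and Swartz \cite{HS}, and we follow their method of deletion and contraction.

\begin{lemma}\label{graph}
(i) If $\Gamma$ has a bridge, then $C(V_\Gamma)$ is acyclic.

(ii) If $\Gamma$ is connected, then $H^sC(V_\Gamma)=0$ for $s\neq|J|-1$.
\end{lemma}

For example, let $\Gamma$ consist of two vertices joined by $k$ edges. Then $C^0=\Q$ and $C^1=H^*_c(\PP^{k-1}\times\mathbb R)\cong\Q[\alpha]/(\alpha^k)$. The differential sends $1$ to $1$. The cohomology lies in $s=1$, and it vanishes if $k=1$.

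\begin{proof}
(i) Let $e$ be a bridge. Multiply the $t_i$ by a common scalar for all $i$ in the component of $\Gamma-e$ containing one end of $e$. This circle acts trivially on $V_{\Gamma-e}$ and rotates the coordinate of $e$. Hence $V_\Gamma/T=(V_{\Gamma-e}/T)\times[0,\infty)$, and the dimension of an orbit increases by one when the last coordinate becomes positive. By the K\"unneth formula, $C(V_\Gamma)$ is the tensor product of $C(V_{\Gamma-e})$ with the acyclic complex $H^0_c(\{0\})\to H^1_c((0,\infty))$.

(ii) We use induction on the number of edges. The case $|J|=1$ is trivial. By (i) we may assume that $\Gamma$ has an edge $e$, from $i$ to $j$, which is neither a loop nor a bridge. The spaces $V_{\Gamma-e}\subset V_\Gamma$ have the same fixed set, so Lemma \ref{ses} applies.

Every orbit in the complement $V_{\Gamma-e}\times\C^*$ meets $V_{\Gamma-e}\times(0,\infty)$ in one orbit of the subtorus $\{t_i=t_j\}$, whose dimension is smaller by one. As a representation of this subtorus, $V_{\Gamma-e}$ is the space $V_{\Gamma/e}$ of the contracted graph. We obtain an exact sequence of complexes
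$$0\to C^{\bullet-1}(V_{\Gamma/e})\to C^\bullet(V_\Gamma)\to C^\bullet(V_{\Gamma-e})\to0 .$$
The graphs $\Gamma/e$ and $\Gamma-e$ are connected, with $|J|-1$ and $|J|$ vertices respectively. By induction, both outer terms have cohomology only for $s=|J|-1$.
\end{proof}

We call a $T$-space \emph{cellular} if it has a finite filtration by closed invariant subspaces whose successive differences, the \emph{cells}, are of the form $V_\Gamma$. A product of cellular spaces is cellular, and the graph of a product cell is obtained by taking the disjoint union of the edge sets.

The compactly supported cohomology of a cellular space, and that of its fixed set, lie in even degrees and have dimension equal to the number of cells. A cellular space is therefore formal. For the same reason, Lemma \ref{ses} applies whenever $Y$, $Y'$ and $Y\setminus Y'$ are cellular. In particular, $C(Y)$ has a filtration whose quotients are the complexes $C(V_\Gamma)$ of the cells.

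\section{Products of projective spaces}\label{sectproj}

From now on $T=(S^1)^n$ is the diagonal torus of $U(n)$. The complex projective space $\PP^{n-1}$ is cellular. Its cells are the sets $\{z_i\neq0,\ z_{i+1}=\dots=z_n=0\}$, whose graphs join the vertex $i$ to all smaller vertices.

\begin{lemma}\label{proj}
Let $n\geq2$ and $m\geq0$. Then $H^0C((\PP^{n-1})^m)$ is spanned by the constant function $1$ on the fixed set, and $H^sC((\PP^{n-1})^m)=0$ for $0<s<n-1$.
\end{lemma}

\begin{proof}
The constant function is a nonzero cocycle, and the statement is clear for $m=0$. It is thus enough to prove, for every cellular $T$-space $Y$, that
\begin{equation}\label{cone}
H^sC(\PP^{n-1}\times Y)\cong H^sC(Y)\qquad\hbox{for }s\leq n-2 .
\end{equation}

We add a vertex $0$. The torus $(S^1)^{n+1}$ acts on $\PP^n$, with coordinates $z_0,\dots,z_n$, and it acts on $Y$ through $T$. Consider in $\PP^n\times Y$ the two closed subspaces $\{z_0=0\}\times Y$ and $\{p\}\times Y$, where $p=[1:0:\dots:0]$. The new circle acts trivially on both. Their complexes are thus $C(\PP^{n-1}\times Y)$ and $C(Y)$.

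The complement of the first subspace is $\{z_0\neq0\}\times Y$. The graph of each of its cells joins $0$ to all other vertices, so it is connected and has $n+1$ vertices. By Lemma \ref{graph}(ii), the complex of this complement has cohomology only for $s=n$. Lemma \ref{ses} gives
$$H^sC(\PP^n\times Y)\cong H^sC(\PP^{n-1}\times Y)\qquad\hbox{for }s\leq n-2.$$

The complement of the second subspace has as cells the products of the sets $\{z_i\neq0,\ z_{i+1}=\dots=z_n=0\}$, for $i\geq1$, with the cells of $Y$. In the graph of such a cell, the vertex $0$ lies on exactly one edge, which is a bridge. By Lemma \ref{graph}(i), the complex of this complement is acyclic. Lemma \ref{ses} gives $H^sC(\PP^n\times Y)\cong H^sC(Y)$ for all $s$, and (\ref{cone}) follows.
\end{proof}

\section{Tuples of unitary matrices}\label{sectunitary}

Let $K$ be one of the groups $SU(n)$, $PU(n)$, $U(n)$ and $SU(n)\times S^1$, with $T$ acting by conjugation. The fixed set of $T$ is a maximal torus $T_K$. The $T$-space $K^g$ is formal, because $H^*(K)$ and $H^*(T_K)$ have the same dimension. We have $B_T(K)=\Lambda N$, where $N=H^1(T_K)$ is a representation of the symmetric group $\Sn$.

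\subsection{Subtori of codimension one}
Let $S$ have codimension one, so that $R_S=\Q[\alpha]$. For a representation $N$ of $\Sn$ we define a free submodule $D_S(N)$ of $R_S\otimes N$. If $S=\{t_i=t_j\}$, we set
$$D_S(N)=(R_S\otimes N^+)\oplus(\alpha R_S\otimes N^-),$$
where $N^+$ and $N^-$ are the eigenspaces of the transposition $(i\,j)$ for $1$ and $-1$. For all other $S$ we set $D_S(N)=R_S\otimes N$. An $\Sn$-equivariant map $N\to N'$ sends $D_S(N)$ into $D_S(N')$.

Let $E=H^0((\PP^{n-1})^T)=\Q^n$ be the permutation representation, with basis $e_1,\dots,e_n$. The next lemma refines the classical description of $H^*(U(n))$ as an exterior algebra on $H^*(\PP^{n-1})$.

\begin{lemma}\label{rankone}
We have $M_S(\PP^{n-1})=D_S(E)$. Moreover $M_S(K)$ is the exterior algebra of $D_S(H^1(T_K))$ over $R_S$.
\end{lemma}

\begin{proof}
If $S$ is not of the form $\{t_i=t_j\}$, then $S$ and $T$ have the same fixed sets and there is nothing to prove. Let $S=\{t_i=t_j\}$.

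The fixed set of $S$ in $\PP^{n-1}$ consists of a line and $n-2$ points. The equivariant cohomology of the line is the set of pairs of polynomials which are congruent modulo $\alpha$. It has the basis $e_i+e_j$, $\alpha(e_i-e_j)$. This proves the first assertion.

The centralizer $K^S$ is the quotient of $SU(2)\times T_0$ by a finite central subgroup, where $T_0$ is a torus. This covering induces isomorphisms in rational cohomology, for the groups and for their maximal tori, and hence also in equivariant cohomology. It identifies $N^+$ with $H^1(T_0)$, and $N^-$ with the line spanned by a generator $\xi$ of the first cohomology of the diagonal circle of $SU(2)$. Under conjugation, $SU(2)$ is the one-point compactification of $\mathbb R\oplus\C$, where $T$ acts on $\C$ by $t_i/t_j$. Its equivariant cohomology has a basis consisting of $1$ and the Thom class. The Thom class restricts to a nonzero multiple of $\alpha\xi$. The K\"unneth formula ends the proof.
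\end{proof}

By the K\"unneth formula, the module $M_S$ of a product is the tensor product over $R_S$ of the modules of the factors. Lemma \ref{rankone} thus describes $M_S$ for $(\PP^{n-1})^m$ and for $K^g$.

\begin{lemma}\label{isogeny}
The maps $SU(n)^g\to PU(n)^g$ and $(SU(n)\times S^1)^g\to U(n)^g$ induce isomorphisms of the complexes $C$, and of the cohomology of the orbit spaces under $T$.
\end{lemma}

\begin{proof}
Both coverings induce $\Sn$-equivariant isomorphisms on $H^1(T_K)$. By Lemma \ref{rankone}, the induced maps on $B_T$ and their inverses are admissible. We conclude by Lemma \ref{functor} and by comparing the spectral sequences.
\end{proof}

\subsection{The vanishing theorem}

\begin{theorem}\label{vanish}
Let $n\geq2$ and $X=SU(n)^g$. Then $H^0C(X)=\Q$, and $H^sC(X)=0$ for $s\notin\{0,n-1\}$. The natural map
$$C^{n-1}(X)=H^*(X/T,X_{n-2}/T)\to H^*(X/T)$$
induces an isomorphism from $H^{n-1}C(X)$ onto the reduced cohomology of $X/T$.
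\end{theorem}

For $n=2$, Lemma \ref{rankone} and (\ref{coker}) give $C^0(X)=\Lambda\Q^g$ and
$$C^1(X)=\bigoplus_m\Lambda^m\Q^g\otimes\Q[\alpha]/(\alpha^m).$$
Hence $H^1C(X)$ is the sum of the spaces $\Lambda^m\Q^g\otimes\alpha^a$ with $0<a<m$. The transposition acts on them by $(-1)^{m+a}$, and the invariants give the polynomial $\Pi_2$ of Section \ref{sectmain}.

\begin{proof}
Let $\delta=e_1+\dots+e_n$. We have $E=\Q\delta\oplus N$, with $N\cong H^1(T_{SU(n)})$. For $j=(j_1,\dots,j_g)\in\{0,\dots,n-1\}^g$ write $|j|=j_1+\dots+j_g$. Let $Y$ be the disjoint union, over all such $j$, of the spaces $(\PP^{n-1})^{|j|}$. Then
$$B_T(X)=\bigoplus_j\Lambda^{j_1}N\otimes\dots\otimes\Lambda^{j_g}N,\qquad B_T(Y)=\bigoplus_jE^{\otimes j_1}\otimes\dots\otimes E^{\otimes j_g}.$$
Let $\pi:B_T(Y)\to B_T(X)$ be given by the projection $E\to N$, followed by exterior multiplication in each of the $g$ groups of factors. Let $\iota:B_T(X)\to B_T(Y)$ be given by antisymmetrization and the inclusion $N\subset E$, normalized so that $\pi\iota$ is the identity.

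The same operations make sense for the modules $D_S(E)$ and $D_S(N)$. Lemma \ref{rankone} therefore shows that $\pi$ and $\iota$ are admissible. By Lemma \ref{functor}, the complex $C(X)$ is a direct summand of $C(Y)$.

Lemma \ref{proj} now gives $H^sC(X)=0$ for $0<s<n-1$. It also shows that $H^0C(X)$ is spanned by the elements $\pi(\delta^{\otimes|j|})$, which vanish unless $j=0$. Finally $C^s(X)=0$ for $s\geq n$.

The second page of the spectral sequence thus consists of the class $1$ and of the last column. The class $1$ survives, so all further differentials vanish. This proves the last assertion.
\end{proof}

\subsection{From the torus to the unitary group}
The following fact is well known.

\begin{lemma}\label{weyl}
For a compact $U(n)$-manifold $X$, pulling back induces an isomorphism $H^*(X/U(n))\cong H^*(X/T)^{\Sn}$.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the normalizer of $T$, so that $H^*(X/\mathcal N)=H^*(X/T)^{\Sn}$. The manifold $U(n)/\mathcal N$ is rationally acyclic. The fibres of $X/\mathcal N\to X/U(n)$ are its orbit spaces under the stabilizers of the points of $X$. By the rational form of Conner's conjecture \cite{Ol}, the orbit space of a rationally acyclic compact manifold under a compact Lie group is rationally acyclic. The Vietoris--Begle theorem gives the result.
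\end{proof}

\section{Hodge numbers and endomorphisms}\label{secthodge}

Let $X=K^g$ with $K$ as in Section \ref{sectunitary}, and let $X_\C$ be its complexification. The polar decomposition is a $U(n)$-equivariant deformation retraction of $X_\C$ onto $X$. It preserves the fixed set of every subtorus.

We use the following theorem of Neeman \cite{Ne} and Schwarz \cite{Sc}. If a complex reductive group $G$, with maximal compact subgroup $G_0$, acts on an affine variety $Z$, then $Z/G_0\to Z\git G$ is a homotopy equivalence. In particular, the natural map $X/U(n)\to\cX(K_\C)$ is a homotopy equivalence, as was shown in \cite{FL}.

Let $\partial X^S$ be the union of the sets $X^{S'}$ with $S'\supsetneq S$, and define $\partial X_\C^S$ in the same way. The same theorem, applied to the complex torus $T_\C$, gives
$$B_S(X)=H^*(X^S/T,\partial X^S/T)=H^*(X_\C^S\git T_\C,\ \partial X^S_\C\git T_\C).$$
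Likewise $H^*(X/T)=H^*(X_\C\git T_\C)$, and the terms of (\ref{coker}) are equivariant cohomology groups of pairs of closed subvarieties of $X_\C$. All these spaces therefore carry mixed Hodge structures \cite{De}. The maps in (\ref{coker}), in Theorem \ref{vanish} and in Lemma \ref{weyl} come from restrictions, pull-backs, cup products and connecting homomorphisms. They are morphisms of mixed Hodge structures. They also commute with the endomorphisms of $F_g$, which act on $X$ and $X_\C$ by equivariant algebraic maps and preserve all the sets $X^S$ and $X_\C^S$.

Among these endomorphisms are the \emph{power maps}, which raise the $c$-th generator to a positive power $k_c$ for each $c$. We say that a class in $A^s(X)$, in $C^s(X)$ or in $H^*_T(X)$ has \emph{type} $(a,j)$ if its reduced degree is $2a+|j|$ and every power map multiplies it by $k_1^{j_1}\cdots k_g^{j_g}$. In $H_T^*(X)$ the reduced degree is the degree.

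\begin{lemma}\label{types}
The spaces $A^s(X)$, $C^s(X)$ and $H^*_T(X)$ are direct sums of their subspaces of type $(a,j)$, with $a\geq0$ and $j\in\mathbb N^g$. These subspaces are finite-dimensional. In $C^s(X)$, the subspace of type $(a,j)$ has Hodge type $(a+|j|,a+|j|)$. The endomorphisms of $F_g$ act on $C^s(X)$ through a polynomial representation of $M_g(\mathbb Z)$.
\end{lemma}

\begin{proof}
We have $B_T(X)=H^*(T_K^g)=\Lambda(N\otimes\Q^g)$. The generators have Hodge type $(1,1)$, and an endomorphism of $F_g$ acts by its matrix on $\Q^g$. The generators of $R_S$ have degree $2$ and Hodge type $(1,1)$, and they are fixed by the endomorphisms. All the assertions thus hold for $R_S\otimes B_T(X)$.

Iterating the surjection in (\ref{coker}), we see that $B_S(X)$ is a quotient of a finite sum of copies of $R_S\otimes B_T(X)$. The quotient map respects reduced degrees, mixed Hodge structures and endomorphisms. The lemma follows from (\ref{strata}) and from the inclusion $H^*_T(X)\subset A^0(X)$.
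\end{proof}

For a graded space $L$ which decomposes into types we write
$$\ch L=\sum_{d,a,j}(-1)^d\dim L^d_{a,j}\ u^ay_1^{j_1}\cdots y_g^{j_g},$$
where $d$ is the cohomological degree. The differentials preserve types and raise $d$ by one. Hence $C(X)$ has the same character $\ch$ as its cohomology, and so does $A(X)$.

\section{Counting by set partitions}\label{sectcount}

\begin{lemma}\label{count}
We have
$$1+\sum_{n\geq1}\ch\big(C(U(n)^g)^{\Sn}\big)\,z^n=\Exp\big((1-u)\Log\cZ\big).$$
\end{lemma}

\begin{proof}
Let $X=U(n)^g$. Given a point of $X$, join $i$ to $j$ whenever one of the $g$ matrices has a nonzero entry in position $(i,j)$. The stabilizer of the point is the subtorus $S$ of all $t$ which are constant on the components of this graph. The nonempty sets $X^{(S)}$ thus correspond to partitions of $\{1,\dots,n\}$.

Let $W_m$ be the compactly supported cohomology of the orbit space, under $(S^1)^m$, of the set of points in $U(m)^g$ with connected graph. The set $X^{(S)}$ is a product over the blocks $b$ of the partition, so that
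$$B_S(X)=\bigotimes_bW_{|b|},\qquad R\otimes_{R_S}B_S(X)=\bigotimes_b\big(\Q[\tau_b]\otimes W_{|b|}\big).$$
Here $\tau_b\in R$ is the sum of the standard generators indexed by $b$. These isomorphisms are compatible with the power maps, and types add under tensor products. The group $\Sn$ permutes the partitions, and it permutes blocks of equal size with the usual signs of the K\"unneth formula.

Set $W=\bigoplus_{m\geq 1}W_m^{\mathfrak S_m}z^m$, and let $\tau$ have degree $2$ and type $(1,0)$. Taking invariants and summing over $n\geq0$, we obtain
$$\bigoplus_nC(U(n)^g)^{\Sn}z^n=\Sym(W),\qquad\bigoplus_nA(U(n)^g)^{\Sn}z^n=\Sym(\Q[\tau]\otimes W),$$
where $\Sym$ denotes the free graded-commutative algebra. The characters of these two spaces are $\Exp(\ch W)$ and $\Exp(\ch W/(1-u))$.

By Theorem \ref{AB}, the character of $A(X)^{\Sn}$ is that of $H_T^*(X)^{\Sn}=H^*_{U(n)}(X)$. Since $X$ is formal, this is the character of $H^*(BU(n))\otimes H^*(U(n))^{\otimes g}$. The algebra $H^*(U(n))$ is exterior on primitive classes of degrees $2i+1$ with $0\leq i<n$, and the $k$-th power map multiplies each of them by $k$. The character is therefore $h_n$.

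We conclude that $\Exp(\ch W/(1-u))=\cZ$, that is, $\ch W=(1-u)\Log\cZ$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Assertion (iii) follows from Lemmas \ref{isogeny} and \ref{weyl} and from the homotopy equivalences of Section \ref{secthodge}.

Let $X=SU(n)^g$. By Theorem \ref{vanish} and Lemma \ref{weyl}, the reduced cohomology of $\cX(SL_n(\C))$ is
$$H=\big(H^{n-1}C(X)\big)^{\Sn}.$$
This identification respects degrees, mixed Hodge structures and endomorphisms. Let $H_{a,j}$ be the part of $H$ of type $(a,j)$, and let $H_{a,m}$ be the sum of the $H_{a,j}$ with $|j|=m$. It has reduced degree $2a+m$ and lies in $s=n-1$, so its degree is $2a+m+n-1$. Lemma \ref{types} gives its Hodge type, which proves (i).

The same lemma shows that $H_{a,m}$ is a subquotient of a polynomial representation of $M_g(\mathbb Z)$. It is therefore itself polynomial, since $M_g(\mathbb Z)$ is Zariski dense in the space of all matrices. The power maps correspond to diagonal matrices, so that
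$$\chi_{a,m}=\sum_{|j|=m}\dim H_{a,j}\ x_1^{j_1}\cdots x_g^{j_g}.$$

It remains to identify these characters. Theorem \ref{vanish} gives
$$\ch C(X)^{\Sn}=1+(-1)^{n-1}\sum_{a,m}u^a\chi_{a,m}(-y_1,\dots,-y_g).$$
By Lemma \ref{isogeny}, the complex $C(U(n)^g)$ is the tensor product of $C(X)$ with $H^*((S^1)^g)$, whose character is $\prod_c(1-y_c)$. Comparing Lemma \ref{count} with (\ref{defPi}), we get $\Pi_n=\sum_{a,m}u^a\chi_{a,m}$. This proves (ii).

Since $H$ is finite-dimensional, $\Pi_n$ is a polynomial with nonnegative coefficients. The formula for the Betti numbers follows from (i) and (ii).\hfill$\Box$

\section{Proof of Theorem \ref{wedge}}

We may assume $n\geq2$. The variety $\cX=\cX(SL_n(\C))$ is homotopy equivalent to the orbit space of the simply connected manifold $SU(n)^g$ under a connected compact group. It is therefore simply connected \cite[II.6]{Br1}. For the rest we use an argument on eigenvalues which goes back to Sullivan \cite{Su}.

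By a theorem of Cirici and Guill\'en \cite{CG}, a simply connected complex algebraic variety, possibly singular, has a rational model with an extra multiplicative grading. This grading is preserved by the differential and splits the weight filtration on cohomology. Multiplying the part of weight $w$ by $2^w$ gives a self-equivalence $\theta$ of the rationalization of $\cX$. It preserves the weight filtration and acts by $2^w$ on $\mathrm{Gr}^W_w$.

Let $\psi$ be the map of $\cX$ induced by squaring all generators of $F_g$. It acts on $H_{a,m}$ by $2^m$, so it is a rational self-equivalence too. The space $H_{a,m}$ has weight $2a+2m$ and degree $d=2a+m+n-1$. It follows that, for $d>0$, the only eigenvalue of $\theta\psi^{-1}$ on $H^d(\cX)$ is $2^{2a+m}=2^{d-n+1}$.

Let $(L,\partial)$ be the minimal Lie model of $\cX$, see \cite{FHT}. It is a free graded Lie algebra of finite type, whose space of indecomposables in degree $k\geq1$ is $H_{k+1}(\cX)$. The equivalence $\theta\psi^{-1}$ is represented by an automorphism of $(L,\partial)$, which has the single eigenvalue $\lambda_k=2^{k-(n-2)}$ on the indecomposables of degree $k$. Filtering by bracket length, we see that its eigenvalues on $L_k$ are of the form $2^{k-l(n-2)}$ with $l\geq1$. They are all at most $\lambda_k$.

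The generalized eigenspace of $\lambda_k$ in $L_k$ maps onto the indecomposables of degree $k$. These eigenspaces therefore generate $L$. They are killed by $\partial$, because all eigenvalues on $L_{k-1}$ are at most $\lambda_{k-1}<\lambda_k$. Hence $\partial=0$, and $(L,\partial)$ is the model of a wedge of spheres.\hfill$\Box$

\section{Right ideals}

We prove Theorem \ref{ideals}. The stratification below is the one used for framed representations of quivers in \cite{ER}, and we combine it with a criterion of Atiyah and Bott \cite{AB}.

The group $G=GL_n(\C)$ acts by change of basis on $Y=G^g\times\C^n$. A point of $Y$ is a right $\C[F_g]$-module structure on $\C^n$ together with a vector $v$. Let $Y^{[m]}$ be the set of points for which $v$ generates a submodule of dimension $m$. The unions $\bigcup_{m'\geq m}Y^{[m']}$ are open. The group $G$ acts freely on $Y^{[n]}$, and taking the annihilator of $v$ identifies the quotient with $\cI_n$.

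Let $P\subset G$ be the stabilizer of $\C^m$. We have $Y^{[m]}=G\times_PY'$, where $Y'$ is the open subset of $P^g\times\C^m$ in which $v$ generates $\C^m$. Thus $Y^{[m]}$ is smooth, of codimension
$$c_m=gm(n-m)+(n-m)-m(n-m)=(n-m)(1+(g-1)m).$$
The variety $Y'$ is a vector bundle over its block diagonal part $Y''$. Hence
$$H^*_G(Y^{[m]})=H^*(\cI_m)\otimes H^*_{GL_{n-m}}(GL_{n-m}^g).$$

For $m<n$, the set $Y''$ is open in the fixed set of the centre of the block $GL_{n-m}$. This centre therefore has no zero weight on the normal bundle of $Y^{[m]}$ along $Y''$. By \cite[Proposition 13.4]{AB}, the equivariant Euler class of the normal bundle is then not a zero divisor. The Gysin sequences of the stratification thus break into short exact sequences of mixed Hodge structures. The contribution of $Y^{[m]}$ is shifted by $2c_m$ in degree and by $(c_m,c_m)$ in Hodge type.

In particular, $H^*(\cI_n)$ is a quotient of $H^*_G(Y)=H^*_G(G^g)$. As in Section \ref{sectcount}, the latter has the Hodge numbers of $H^*(BG)\otimes H^*(G)^{\otimes g}$. The generator of degree $2i+1$ of $H^*(G)$ has Hodge type $(i+1,i+1)$. Hence all Hodge types are of the form $(i,i)$, and the mixed Hodge series of $H^*_G(Y)$ is $h_n$ evaluated at $u=qt^2$ and $y=-qt$. Adding the contributions of the strata gives (\ref{recI}).\hfill$\Box$

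\section{Conclusion}

Our results concern rational cohomology and groups of type $A$. Sections \ref{sectAB} and \ref{secthodge} make sense for every compact connected Lie group, but the reduction to projective spaces uses the permutation representation of $\Sn$. We do not know whether Theorem \ref{vanish} holds for all simple groups, with $n-1$ replaced by the rank. Torsion in the integral cohomology is also left open.

The coefficients of $\Pi_n$ are nonnegative because they count spheres, and this is not visible on Formula (\ref{defPi}). It would be interesting to find combinatorial objects which they enumerate, as indecomposable permutations do for right ideals.

\end{document}
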